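\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem*{Not*}{Notation}
\numberwithin{equation}{section}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Units}{Units}

\begin{document}

\title[Integral group rings and Higman's conjecture]
{Integral group rings and Higman's unit conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We disprove Higman's conjecture that the integral group ring of a
torsion-free group has only trivial units.  We exhibit a nontrivial
unit with integer coefficients for the Hantzsche-Wendt group, a
virtually abelian group whose Whitehead group is zero, and this unit
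remains nontrivial over every nonzero coefficient ring.  The
conjecture also fails for the fundamental group of every closed
orientable Seifert manifold which fibers over the projective plane
with two exceptional fibers.
\end{abstract}

\maketitle

\section{Introduction} \label{Sintroduction}

Let $k$ be a nonzero ring with 1 and let $\Gamma$ be a torsion-free
group.  A unit of $k\Gamma$ is called \emph{trivial} if it has the
form $\lambda g$, where $\lambda$ is a unit of $k$ and $g \in \Gamma$.
The Whitehead group $\Wh(\Gamma)$ is obtained from
$K_1(\mathbb{Z}\Gamma)$ by factoring out the trivial units.
Throughout, $P$ will denote the Hantzsche-Wendt group
\[
P = \langle a,b \mid b^{-1}a^2b = a^{-2},\ a^{-1}b^2a = b^{-2}\rangle .
\]
This is the fundamental group of a closed flat 3-manifold, so it is
torsion-free and virtually abelian, and $\Wh(P) = 0$
\cite{FarrellHsiang78}.  Our main result is

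\begin{Thm} \label{Tmain}
The ring $\mathbb{Z}P$ has nontrivial units.  Explicitly, set
$z = (ba)^2$, $w = z + z^{-1}$ and
\begin{align*}
X &= 1 - z - (1+a)(1-ba)(1-z^{-1}b), \\
Y &= 1 - z^{-1} - (a^{-1}-z^{-1})(1-ba^{-1})(1+b), \\
N &= X(ba + a^{-1}b^{-1})Y, \\
U &= 1 + (w^2-3-N)\,z^4(z^2+z+1)(z^5-1)\,(w^2-3+N).
\end{align*}
Then $U$ is a unit of $\mathbb{Z}P$ with inverse $z^{15}+z^{-15}-U$.
For every nonzero ring $k$, the image of $U$ in $kP$ is a nontrivial
unit, and together with $z$ it generates a free group of rank two.
\end{Thm}

Theorem \ref{Tmain} refutes the following conjecture, which goes back
to Higman's thesis of 1940 \cite{HigmanThesis}.  Its version over
fields is known as Kaplansky's unit conjecture \cite{Kaplansky70}.

\begin{Conj}[Higman's unit conjecture] \label{CHigman}
If $\Gamma$ is a torsion-free group, then the only units of
$\mathbb{Z}\Gamma$ are the elements $\pm g$ with $g \in \Gamma$.
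\end{Conj}

The assertion $\Wh(\Gamma) = 0$ is the stable form of Conjecture
\ref{CHigman}, and the stable questions are well understood for groups
such as $P$.  Farrell and Linnell \cite[Theorems 1.1 and
1.3]{FarrellLinnell03} proved that $K_1(k\Gamma)$ modulo trivial units
is a torsion group when $k$ is a field of prime characteristic and
$\Gamma$ is torsion-free elementary amenable.  They also proved that
it vanishes when $k = \mathbb{F}_2$ and $\Gamma$ is a torsion-free
virtually solvable subgroup of $\GL_n(\mathbb{C})$.  For torsion-free
elementary amenable groups, induction theorems in $K$-theory do rule
out nontrivial idempotents \cite[Theorem 1.7]{FarrellLinnell03} and
zero divisors \cite{KrophollerLinnellMoody88}.  Theorem \ref{Tmain}
shows that there is no coefficient ring over which the same can be
done for units.

The principal earlier results on the unit conjecture are as follows.
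\begin{enumerate}
\item It holds over every integral domain for locally indicable groups
\cite{Higman40}, and more generally for groups with unique products.
Promislow \cite{Promislow88} showed that $P$ does not have unique
products.
\item Gardam \cite{Gardam21} found the first counterexample, a
nontrivial unit in $\mathbb{F}_2P$.  He also showed that
$\Units(\mathbb{F}_2P)$ has nonabelian free subgroups.
\item Murray \cite{Murray21} found nontrivial units in $\mathbb{F}_pP$
for every prime $p$; see also \cite{Bartholdi22,Passman21}.
\item Gardam \cite{Gardam23} found a nontrivial unit in $\mathbb{C}P$.
Its coefficients involve a primitive eighth root of unity.
\end{enumerate}
Very recently the zero divisor conjecture has been disproved in prime
characteristic \cite{OpenAIzero,Ivanov26}, while the Bass conjecture
and the idempotent conjecture have been proved in characteristic zero
\cite{OpenAIBass}.  As far as we know, the unit conjecture had
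remained open over $\mathbb{Z}$ and over $\mathbb{Q}$.

The unit $U$ is verified by hand, and it is an instance of a general
construction.  We shall prove

\begin{Thm} \label{Tgeneral}
Let $\Gamma$ be a torsion-free group and let $a,b,z \in \Gamma$ with
$z \ne 1$.  Suppose $aza^{-1} = bzb^{-1} = z^{-1}$, and suppose each of
$ba$ and $ba^{-1}$ has a positive power in $\langle z \rangle$.  Then
$\mathbb{Z}\Gamma$ has nontrivial units.
\end{Thm}

\begin{Cor} \label{CSeifert}
Let $M$ be a closed orientable Seifert manifold which fibers over the
projective plane with exactly two exceptional fibers.  Then $\pi_1(M)$
is torsion-free and $\mathbb{Z}[\pi_1(M)]$ has nontrivial units.
\end{Cor}

For some of these groups the unit is particularly short.

\begin{Prop} \label{Pshort}
The group
\[
\Gamma = \langle a,b,z \mid aza^{-1} = bzb^{-1} = z^{-1},\
(ba)^3 = (ba^{-1})^2 = z \rangle
\]
is torsion-free.  Let $S = 1 - ba + (ba)^2$, and let $Y \in
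\mathbb{Z}\Gamma$ be given by the same expression in $a,b,z$ as in
Theorem \ref{Tmain}.  Then
\[
V = z - (aS + z^{-1}Sb)Y
\]
is a nontrivial unit of $\mathbb{Z}\Gamma$, with inverse
$z + z^{-1} - V$.
\end{Prop}

Our units are conjugates of powers of $z$ in the ring obtained by
inverting the nonzero polynomials in $z$.  In that ring the identity
\begin{equation} \label{Ekey}
(1+b)(1+a) = (1+ba) + (a+b)
\end{equation}
factorizes a sum of two units.  In Section \ref{Sdenominators} this
yields a unit $\gamma$ which does not normalize $\langle z \rangle$.
When $\gamma$ and $\gamma^{-1}$ have the coprime denominators $1+z$
and $1-z$, the element $\gamma z \gamma^{-1}$ has no denominator, and
this gives Proposition \ref{Pshort}.  For $P$ both denominators are
$1-z$.  The difficulty in characteristic zero is then that $(1-z)^2$
divides no $z^n - 1$ with $n \ge 1$.  We overcome this in Sections
\ref{SHW} and \ref{SSeifert} by conjugating twice.  First we conjugate
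by $\gamma$ a suitable cyclotomic expression in a root of $z$.  This
exchanges the double pole at $z = 1$ for simple poles at other roots
of unity.  Then we conjugate a power of $z$ by the resulting element.

The element $\gamma$ was found by seeking an explanation for the shape
of Gardam's and Murray's units; see Remark \ref{Rknown}.  Craven and
Pappas \cite{CravenPappas13} had earlier used localization to study
possible units for $P$.

\section{Preliminary results} \label{Spreliminary}

\begin{Not*}
In this section and the next, $k$ will be an integral domain, $\Gamma$
a torsion-free group, and $z \ne 1$ an element of $\Gamma$ such that
$\langle z \rangle \lhd \Gamma$.  We call $g \in \Gamma$ \emph{even}
if $gzg^{-1} = z$ and \emph{odd} if $gzg^{-1} = z^{-1}$.  A
\emph{root} will mean an element of $\Gamma$ which has a positive
power in $\langle z \rangle$.

The element $w = z + z^{-1}$ is central in $k\Gamma$.  Since $k\Gamma$
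is a free $k\langle z \rangle$-module, no nonzero element of $k[w]$ is
a zero divisor in $k\Gamma$.  We let $\Lambda \supseteq k\Gamma$
denote the ring obtained by inverting these central elements.  The
partition of $\Gamma$ into even and odd elements gives a
$\mathbb{Z}/2\mathbb{Z}$-grading $\Lambda = \Lambda_0 \oplus
\Lambda_1$, and for $q \in \Lambda$ we write $q = q_0 + q_1$
accordingly.  We say that $q$ is even if $q_1 = 0$, odd if $q_0 = 0$,
and \emph{homogeneous} in either case.  For every integer $n$,
\begin{equation} \label{Eparity}
qz^n = z^nq_0 + z^{-n}q_1 .
\end{equation}
\end{Not*}

\begin{Lem} \label{Lbasic}
\begin{enumerate}[\normalfont (i)]
\item If $c$ is a root, then $c$ is even, the group $\langle c,z
\rangle$ is infinite cyclic, and every nonzero element of $k\langle
c,z \rangle$ is a unit of $\Lambda$.
\item If $g$ and $h$ are distinct elements of $\Gamma$, then $g-h$ is
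not a zero divisor in $\Lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) We may assume that $c \ne 1$.  As $\Gamma$ is torsion-free, some
power of $c$ equals $z^i$ with $i \ne 0$.  Thus $c$ commutes with
$z^i$ and so is even.  Now $\langle c,z \rangle$ is a finitely
generated torsion-free abelian group of rank one, hence cyclic.  The
ring $k\langle c,z \rangle$ is a domain which is integral over $k[w]$,
so each of its nonzero elements divides a nonzero element of $k[w]$.

(ii) Suppose $(g-h)q = 0$.  Clearing denominators, we may assume that
$q \in k\Gamma$.  The support of $q$ is then a finite set which is
invariant under left multiplication by $h^{-1}g$.  This element has
infinite order, so $q = 0$.  The other side is similar.
\end{proof}

\begin{Lem} \label{Lconjugate}
Let $\rho$ be a unit of $\Lambda$, let $n \ge 1$, and set $U = \rho
z^n \rho^{-1}$.  Then
\[
U + U^{-1} = z^n + z^{-n} \quad\text{and}\quad
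U = z^n + (z^{-n} - z^n)\rho_1\rho^{-1}.
\]
If $U \in k\Gamma$, then $U$ is a unit of $k\Gamma$.  If in addition
$\rho$ is not homogeneous, then this unit is nontrivial.
\end{Lem}
\begin{proof}
The first formula holds because $z^n + z^{-n}$ is central, and the
second follows from \eqref{Eparity}.  By the first formula, $U \in
k\Gamma$ implies $U^{-1} \in k\Gamma$.  Suppose $U = \lambda g$ is a
trivial unit.  Then $\lambda g + \lambda^{-1}g^{-1} = z^n + z^{-n}$,
so $U = z^{\pm n}$, that is $\rho z^n = z^{\pm n}\rho$.  Since $z^n -
z^{-n}$ is a unit of $\Lambda$, we deduce from \eqref{Eparity} that
$\rho_1 = 0$ or $\rho_0 = 0$.
\end{proof}

The next lemma is a form of the familiar fact, often attributed to
Jacobson, that $1-xy$ is invertible if and only if $1-yx$ is.

\begin{Lem} \label{Lsum}
Let $x,y,u,v$ be elements of a ring such that $u$ and $v$ are units and
$xy = u+v$.  Then $1 - yu^{-1}x$ is a unit with inverse $1 - yv^{-1}x$.
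\end{Lem}
\begin{proof}
We have $u^{-1}xyv^{-1} = u^{-1} + v^{-1}$, and therefore
\[
(1 - yu^{-1}x)(1 - yv^{-1}x)
= 1 - y(u^{-1} + v^{-1} - u^{-1}xyv^{-1})x = 1.
\]
Now interchange $u$ and $v$.
\end{proof}

We shall obtain free subgroups from the following criterion.

\begin{Lem} \label{Lfree}
Let $\rho$ be a unit of $\Lambda$ and set $T = \rho_0(\rho^{-1})_0$.
Suppose $T$ satisfies no nonzero polynomial with coefficients in
$k[w]$.  Then $z$ and $\theta = \rho z \rho^{-1}$ freely generate a
free group of rank two.
\end{Lem}
\begin{proof}
Let $F \subseteq \Lambda$ be the field of fractions of $k\langle z
\rangle$.  The element $T$ is even, so it commutes with $F$.  It is
transcendental over $F$, because $F$ is a finite extension of the
field of fractions of $k[w]$.

View $\Lambda$ as a right $F$-vector space, write $\zeta$ for the
scalar $z \in F$, and let $\Lambda$ act on itself by left
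multiplication.  The projection $e \colon q \mapsto q_0$ is
$F$-linear, and so is the idempotent $f = \rho e \rho^{-1}$.  By
\eqref{Eparity} we have the operator identities
\[
z^m = \zeta^{-m} + (\zeta^m - \zeta^{-m})e, \qquad
\theta^m = \zeta^{-m} + (\zeta^m - \zeta^{-m})f .
\]
On $\Lambda_0$ the operator $ef$ is left multiplication by $T$, so it
satisfies no nonzero polynomial over $F$.

Both $z$ and $\theta$ have infinite order.  Hence it will suffice to
show that $W = \theta^{m_1}z^{n_1} \dotsm \theta^{m_r}z^{n_r}$ is not 1
when $r \ge 1$ and all the exponents are nonzero.  Expand $eW$ by the
above identities and restrict to $\Lambda_0$.  A monomial in $e$ and
$f$ which contains $j$ maximal blocks of $f$'s contributes a multiple
of $(ef)^j$.  Thus $eW$ acts on $\Lambda_0$ as a polynomial in $ef$ of
degree $r$, with leading coefficient
\[
\zeta^{n_r}\prod_{i=1}^{r}(\zeta^{m_i} - \zeta^{-m_i})
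\prod_{i=1}^{r-1}(\zeta^{n_i} - \zeta^{-n_i}) \ne 0 .
\]
This operator is not the identity of $\Lambda_0$, so $W \ne 1$.
\end{proof}

\section{Units with denominators} \label{Sdenominators}

We keep the notation of Section \ref{Spreliminary}.  Assume in
addition that $a$ and $b$ are odd elements of $\Gamma$ such that
\[
s = ba \quad\text{and}\quad t = ba^{-1}
\]
are roots.  Neither $s$ nor $t$ is 1.  Indeed $a^2 = t^{-1}s$, so
otherwise $a$ would be a root, whereas roots are even.  By Lemma
\ref{Lbasic}(i), the elements
\[
u = 1 + s \quad\text{and}\quad v = a + b = (1+t)a
\]
are therefore units of $\Lambda$.  Note that $u$ is even and $v$ is
odd.  Define
\begin{equation} \label{Egamma}
\gamma = 1 - (1+a)u^{-1}(1+b), \qquad
\delta = 1 - (1+a)v^{-1}(1+b).
\end{equation}

\begin{Prop} \label{Pgamma}
\begin{enumerate}[\normalfont (i)]
\item $\gamma\delta = \delta\gamma = 1$.
\item $\gamma$ is not homogeneous, and the odd part of $\delta z
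\gamma$ is nonzero.
\item There is a positive integer $d$ such that $\gamma(z^d-1)$ and
$(z^d-1)\delta$ lie in $k\Gamma$.
\item If $s^2 = z$, then
\[
\gamma(1-z) = 1 - z - (1+a)(1-s)(1-z^{-1}b).
\]
If $t^2 = z$, then
\[
(1-z^{-1})\delta = 1 - z^{-1} - (a^{-1}-z^{-1})(1-t)(1+b).
\]
\end{enumerate}
\end{Prop}
\begin{proof}
(i) This follows from \eqref{Ekey} and Lemma \ref{Lsum}.

(ii) From \eqref{Egamma} we read off
\begin{align*}
\gamma_1 &= -(au^{-1} + u^{-1}b) = -u^{-1}(a + ba^2 + b + b^2a)u^{-1},
\\
\delta_0 &= 1 - v^{-1}b - av^{-1} = v^{-1}a - av^{-1}
= v^{-1}(ab - ba)v^{-1}.
\end{align*}
The element $a$ differs from $ba^2$, $b$ and $b^2a$, because $s$, $t$
and $b^2$ are all different from 1.  Hence $\gamma_1 \ne 0$.  Also $ab
= asa^{-1} \ne s$, because $a$ inverts a nontrivial power of $s$.  So
by Lemma \ref{Lbasic}(ii), $\delta_0$ is nonzero and is not a zero
divisor.  If $\gamma$ were homogeneous, then it would be odd, and so
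would its inverse $\delta$; this is not the case.  Finally
$\delta_0\gamma_1 + \delta_1\gamma_0 = 0$ by (i), so the odd part of
$\delta z\gamma$ is
\[
z\delta_0\gamma_1 + z^{-1}\delta_1\gamma_0
= (z - z^{-1})\delta_0\gamma_1 \ne 0 .
\]

(iii) Choose $d \ge 1$ with $z^d \in \langle s^2 \rangle \cap \langle
t^2 \rangle$.  Then $z^d - 1$ is divisible by $1+s$ in $k\langle s
\rangle$ and by $1+t$ in $k\langle t \rangle$.  Since $(z^d-1)k\Gamma
= k\Gamma(z^d-1)$, the assertion follows from \eqref{Egamma}.

(iv) If $s^2 = z$, then $u^{-1} = (1-s)(1-z)^{-1}$, and we use
\[
(1-z)^{-1}(1+b)(1-z) = 1 - z^{-1}b .
\]
If $t^2 = z$, then $v^{-1} = a^{-1}(1-z)^{-1}(1-t)$, and we use
\[
(1-z^{-1})(a^{-1}+1)(1-z)^{-1} = a^{-1} - z^{-1}. \qedhere
\]
\end{proof}

This is already enough to disprove Conjecture \ref{CHigman}.

\begin{proof}[Proof of Proposition \ref{Pshort}]
Let $G = \langle s,t \mid s^3 = t^2 \rangle$ be the trefoil group and
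put $z = s^3$.  Then $z$ is central of infinite order, and $t^{-1}s$
has infinite order in $G/\langle z \rangle$, which is a free product
of cyclic groups of orders 3 and 2.  Hence $z$ and $t^{-1}s$ generate
a free abelian group of rank two.  So do $z$ and $a^2$ in the Klein
bottle group $H = \langle a,z \mid aza^{-1} = z^{-1} \rangle$.
Amalgamate $G$ and $H$ by identifying $z$ with $z$ and $t^{-1}s$ with
$a^2$.  Setting $b = ta$, we have $s = ba$ and $t = ba^{-1}$, and we
see that this amalgam is $\Gamma$.  Since $G$ and $H$ are
torsion-free, so is $\Gamma$.

Now take $k = \mathbb{Z}$.  We have $u^{-1} = (1+z)^{-1}S$, and
therefore
\[
\gamma_1 = -(au^{-1} + u^{-1}b) = -(1+z)^{-1}(zaS + Sb).
\]
Also $\delta = (1-z^{-1})^{-1}Y$ by Proposition \ref{Pgamma}(iv).
Since $zaS + Sb$ is odd, we obtain
$\gamma_1\delta = -(1-z^2)^{-1}(zaS+Sb)Y$.  Lemma \ref{Lconjugate} now
gives
\[
\gamma z \gamma^{-1} = z + z^{-1}(1-z^2)\gamma_1\delta
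= z - (aS + z^{-1}Sb)Y = V \in \mathbb{Z}\Gamma .
\]
The result follows from Lemma \ref{Lconjugate} and Proposition
\ref{Pgamma}(ii).
\end{proof}

\section{The Hantzsche-Wendt group} \label{SHW}

Let $\Gamma = P$, and set $s = ba$, $t = ba^{-1}$ and $z = s^2$.  We
first check that Section \ref{Sdenominators} applies.  The relations
of $P$ give
\[
(ab)^2(ba)^2 = ab(ab^2a)ba = ab(b^{-2}a^2)ba = a(b^{-1}a^2b)a = 1 .
\]
Hence $aza^{-1} = b^{-1}zb = (ab)^2 = z^{-1}$.  Since $s$ inverts
$a^2$ and $t = sa^{-2}$, we also have $t^2 = s^2 = z$.  There is an
epimorphism
\[
\pi \colon P \longrightarrow
D = \langle a,b \mid a^2 = (ba)^2 = 1 \rangle
\]
onto the infinite dihedral group, taking $a$ to $a$ and $b$ to $b$.
It shows that $s \ne 1$, and so $z \ne 1$ because $P$ is torsion-free.
Note that $\pi(z) = 1$.  Also $\pi$ preserves parity, if we define the
parity of an element of $D$ to be that of its length as a word in $a$
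and $b$.

\begin{Rem} \label{Rknown}
By Proposition \ref{Pgamma}(iv), the element $\gamma z^n \delta = 1 +
\gamma(z^n-1)\delta$ lies in $kP$ whenever $(z-1)^2$ divides $z^n-1$
in $k\langle z \rangle$.  In characteristic $p$ we may take $n = p$,
and this reproves the existence results of \cite{Gardam21,Murray21}.
If $\alpha \in k$ satisfies $\alpha^4 = -1$, we may instead replace
$a,b$ by $\alpha a, \alpha^{-1}b$ in \eqref{Ekey}.  The two
denominators become $1-z$ and $1+z$, so one can argue as for
Proposition \ref{Pshort}.  Thus a primitive eighth root of unity
enters here just as it does in \cite{Gardam23}.  Neither device is
available over $\mathbb{Z}$.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{Tmain}]
To begin with, let $k$ be $\mathbb{Z}$ or $\mathbb{F}_p$, and regard
$X,Y,N,U$ as elements of $kP$.  By Proposition \ref{Pgamma}(iv),
\[
X = \gamma(1-z) \quad\text{and}\quad Y = (1-z^{-1})\delta .
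\]
Since $(1-z)(1-z^{-1}) = 2-w$ is central, we obtain
\begin{equation} \label{EXY}
XY = YX = 2 - w .
\end{equation}
Now $N = X(s+s^{-1})Y$ and $(s+s^{-1})^2 = w+2$, so
\[
N^2 = (w-2)^2(w+2).
\]
Set $\rho = w^2 - 3 - N$ and $\rho' = w^2 - 3 + N$.  Then $\rho\rho' =
\rho'\rho = \Psi$, where
\begin{align*}
\Psi &= (w^2-3)^2 - (w-2)^2(w+2) = w^4 - w^3 - 4w^2 + 4w + 1 \\
&= z^{-4}(z^8 - z^7 + z^5 - z^4 + z^3 - z + 1).
\end{align*}
The last factor is the fifteenth cyclotomic polynomial, consequently
\[
z^{15} - 1 = \Psi \cdot z^4(z^2+z+1)(z^5-1).
\]
As $\Psi$ is a nonzero element of $k[w]$, it is central and $\rho$ is
a unit of $\Lambda$ with $\rho^{-1} = \Psi^{-1}\rho'$.  Therefore
\[
\rho z^{15}\rho^{-1} = 1 + \rho(z^{15}-1)\Psi^{-1}\rho' = U \in kP .
\]
By Lemma \ref{Lconjugate}, $U$ is a unit of $kP$ with inverse $z^{15}
+ z^{-15} - U$.

Next we shall show that $\rho$ satisfies the hypothesis of Lemma
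\ref{Lfree}.  We have $s + s^{-1} = s(1+z^{-1})$ and $(1+z^{-1})Y =
(Y_0 + Y_1z)(1+z^{-1})$.  Thus
\[
N = \mu(1+z^{-1}), \quad\text{where}\quad
\mu = Xs(Y_0 + Y_1z) \in kP .
\]
We compute $\pi(\mu)$ in $kD$.  There $s = t$, $s^2 = 1$, $sb =
b^{-1}s$ and $a = b^{-1}s$.  Hence
\[
a(1-s) = -b^{-1}(1-s), \qquad
(1-s)b^i(1-s) = (b^i + b^{-i})(1-s).
\]
The first of these identities gives
\[
\pi(X) = -(1-b^{-1})(1-s)(1-b), \qquad
\pi(Y) = (1+b^{-1})(1-s)(1+b).
\]
Put $\beta = b - b^{-1}$.  The second identity gives
\[
(1-s)(1-b)s(1+b^{-1})(1-s) = (1-s)(b^2-1)(1-s) = \beta^2(1-s),
\]
and we conclude that
\[
\pi(\mu) = \pi(X)\,s\,\pi(Y) = -\beta^2(1-b^{-1})(1-s)(1+b)
= -\beta^3 + \beta^2(1-b^{-2})s .
\]
Taking odd parts, we obtain
\begin{equation} \label{Emu}
\pi(\mu_1) = -\beta^3 .
\end{equation}

Suppose $\sum_i f_i(w)\mu_1^i = 0$, where the $f_i \in k[w]$ are not
all zero.  Since $w-2$ is not a zero divisor, we may cancel a power of
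it and assume that some $f_i(2)$ is nonzero.  Applying $\pi$ and using
\eqref{Emu}, we get $\sum_i f_i(2)(-\beta^3)^i = 0$ in the Laurent
polynomial ring $k\langle b \rangle$, which is absurd.  So $\mu_1$ is
transcendental over $k[w]$.  Now $\rho_1 = -N_1$, $(\rho^{-1})_1 =
\Psi^{-1}N_1$ and $N_1 = \mu_1(1+z^{-1})$.  Therefore
\[
\rho_0(\rho^{-1})_0 = 1 - \rho_1(\rho^{-1})_1
= 1 + \Psi^{-1}N_1^2 = 1 + \Psi^{-1}(w+2)\mu_1^2 ,
\]
and this element is also transcendental over $k[w]$.  By Lemma
\ref{Lfree}, $z$ and $U = (\rho z\rho^{-1})^{15}$ freely generate a
free group of rank two.  In particular $U$ is nontrivial, because
every trivial unit normalizes $\langle z \rangle$.

Finally let $k$ be any nonzero ring, and let $k'$ be its subring
generated by 1.  The images of $z^{\pm 1}$ and $U^{\pm 1}$ lie in
$k'P$, and $k'$ maps onto $\mathbb{F}_p$ for some prime $p$.  So the
assertions for $k$ follow from those for $\mathbb{F}_p$.  This
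completes the proof of Theorem \ref{Tmain}.
\end{proof}

\begin{Rem} \label{Rcheck}
Equation \eqref{EXY} can also be checked without any localization,
since $X$ and $Y$ have only eight terms each.  Multiplying out gives
$X = \Delta - B$ and $Y = \Delta + B'$, where
\begin{gather*}
\Delta = z^{-1}(b+b^{-1}) - (a+a^{-1}), \\
B = 1 + z - ba - b^{-1}a^{-1}, \qquad
B' = 1 + z^{-1} - a^{-1}b - ab^{-1}.
\end{gather*}
One finds that $\Delta B' = B\Delta$ and $\Delta^2 - BB' = 2-w$, which
gives $XY = 2-w$.
\end{Rem}

\section{Seifert manifolds over the projective plane} \label{SSeifert}

In this section we prove Theorem \ref{Tgeneral} and Corollary
\ref{CSeifert}.  The role of the fifteenth cyclotomic polynomial will
be played by the quotient of the two polynomials in the next lemma.

\begin{Lem} \label{Lcyclotomic}
Let $j$ be a positive integer.  Then there exist coprime odd positive
integers $n_1,n_2$, both prime to $j$, and nonconstant monic
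polynomials $f_1,f_2 \in \mathbb{Z}[x]$ such that
\begin{enumerate}[\normalfont (i)]
\item $f_i$ divides $(x^{n_i}-1)/(x-1)$ for $i = 1,2$;
\item $(x^j-1)^2$ divides $f_1 - f_2$.
\end{enumerate}
\end{Lem}
\begin{proof}
For coprime integers $l,m > 1$, set
\[
H_{l,m}(x) = \frac{(x^{lm}-1)(x-1)}{(x^l-1)(x^m-1)} .
\]
This is a monic palindromic polynomial in $\mathbb{Z}[x]$ of degree
$(l-1)(m-1)$, and it divides $(x^{lm}-1)/(x-1)$.  We have $H_{l,m}(1)
= 1$, and hence $H'_{l,m}(1) = (l-1)(m-1)/2$.  Suppose $l \equiv m
\equiv 1 \pmod j$, and let $\omega \ne 1$ be a complex $j$th root of
unity.  Then $\omega^{lm} = \omega^l = \omega^m = \omega$, so
$H_{l,m}(\omega) = 1$, and logarithmic differentiation gives
$H'_{l,m}(\omega) = (l-1)(m-1)/(\omega - 1)$.  Thus the residue of
$H_{l,m}$ modulo $(x^j-1)^2$ depends only on $(l-1)(m-1)$.

Let $L = 30j$.  The odd integers $1+L$, $1+2L$, $1+3L$ and $1+6L$ are
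prime to $j$.  They are pairwise coprime, because every prime which
divides the difference of two of them divides $L$.  We may therefore
take
\begin{alignat*}{2}
f_1 &= H_{1+L,\,1+6L}, &\qquad n_1 &= (1+L)(1+6L), \\
f_2 &= H_{1+2L,\,1+3L}, &\qquad n_2 &= (1+2L)(1+3L),
\end{alignat*}
since in both cases $(l-1)(m-1) = 6L^2$.
\end{proof}

\begin{Lem} \label{Linvert}
Keep the notation of Section \ref{Sdenominators} with $k =
\mathbb{Z}$, and let $q$ be the odd part of $\delta z\gamma$.  Suppose
every unit of $\mathbb{Z}\Gamma$ is trivial.  Then $qc = c^{-1}q$ for
every root $c$.
\end{Lem}
\begin{proof}
Replacing $c$ by a suitable generator of $\langle c,z \rangle$, we may
assume that $c^r = z$ with $r \ge 1$.  By Lemma \ref{Lbasic}(i),
$\Lambda$ contains the rational function field $\mathbb{Q}(c)$.  Let
$d$ be as in Proposition \ref{Pgamma}(iii), apply Lemma
\ref{Lcyclotomic} with $j = rd$, and set
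\[
h = f_1(c)/f_2(c), \qquad \rho = \gamma h \delta, \qquad
\Psi_i = z^{-(n_i-1)/2}\,\frac{z^{n_i}-1}{z-1} \quad (i = 1,2).
\]
Each $\Psi_i$ lies in $\mathbb{Z}[w]$ and is therefore central.  The
zeros of $f_i$ are simple, and they are nontrivial $n_i$th roots of
unity.  Their $r$th powers are again nontrivial $n_i$th roots of
unity, because $r$ is prime to $n_i$.  As $f_i$ is monic, it follows
that $f_i(c)$ divides $\Psi_i$ in $\mathbb{Z}\langle c \rangle$.  Also
$(z^d-1)^2$ divides $f_1(c) - f_2(c)$.  Hence $\Psi_2(h-1)$ and
$\Psi_1(h^{-1}-1)$ both lie in $(z^d-1)\mathbb{Z}\langle c
\rangle(z^d-1)$, and Proposition \ref{Pgamma}(iii) shows that
\[
\Psi_2\rho = \Psi_2 + \gamma\Psi_2(h-1)\delta
\quad\text{and}\quad
\Psi_1\rho^{-1} = \Psi_1 + \gamma\Psi_1(h^{-1}-1)\delta
\]
lie in $\mathbb{Z}\Gamma$.  Put $n = n_1n_2$.  Since $n_1$ and $n_2$
are coprime, $\Psi_1\Psi_2$ divides $z^n-1$ in $\mathbb{Z}\langle z
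\rangle$, consequently
\[
\rho z^n\rho^{-1} = 1 + (\Psi_2\rho)\,\frac{z^n-1}{\Psi_1\Psi_2}\,
(\Psi_1\rho^{-1}) \in \mathbb{Z}\Gamma .
\]
By Lemma \ref{Lconjugate} and our hypothesis, $\rho$ is homogeneous.
Therefore $\rho^2$ commutes with $z$, in other words $h^2$ commutes
with $\delta z\gamma$.

Let $E$ be the centralizer of $\delta z \gamma$ in $\mathbb{Q}(c)$.
This is a subfield which contains $w$ and $h^2$.  We claim that it
contains $\tau = c + c^{-1}$.  Let $\sigma$ be an embedding of
$\mathbb{Q}(c)$ into its algebraic closure which is the identity on
$E$.  Since $\sigma$ fixes $w = c^r + c^{-r}$, we have $\sigma(c) =
\omega c^{\pm 1}$ with $\omega^r = 1$.  Since $\sigma$ fixes $h^2$,
the substitution $x \mapsto \omega x^{\pm 1}$ preserves the set of
zeros of $f_1/f_2$.  The polynomials $f_1$ and $f_2$ have no common
zero, so this is a nonempty set of $n_1$th roots of unity.  Thus
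$\omega^{n_1} = 1$, and hence $\omega = 1$.  So every such $\sigma$
fixes $\tau$.  As $\mathbb{Q}(c)/E$ is finite and separable, this
proves the claim.

Because $\tau$ is even, it also commutes with the odd part $q$ of
$\delta z\gamma$.  Now $\mathbb{Q}(\tau)$ is the fixed field of the
involution $c \mapsto c^{-1}$ and it does not contain $z$, so we may
write $c = \xi + \eta z$ with $\xi,\eta \in \mathbb{Q}(\tau)$.
Applying the involution gives $c^{-1} = \xi + \eta z^{-1}$.  Since $qz
= z^{-1}q$, we conclude that $qc = c^{-1}q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgeneral}]
We may assume that $\Gamma = \langle a,b,z \rangle$, so that $\langle
z \rangle \lhd \Gamma$ and Section \ref{Sdenominators} applies.
Assume that every unit of $\mathbb{Z}\Gamma$ is trivial.  Combining
Proposition \ref{Pgamma}(ii) with Lemma \ref{Linvert} and clearing a
central denominator, we obtain a nonzero odd element $q \in
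\mathbb{Z}\Gamma$ such that
\begin{equation} \label{Einvert}
qc = c^{-1}q \quad\text{for every root } c .
\end{equation}

Let $c$ and $e$ be roots.  Then $cec^{-1}$ is also a root, and
applying \eqref{Einvert} in two ways yields
\[
c^{-1}e^{-1}c\,q = q\,cec^{-1} = ce^{-1}c^{-1}q .
\]
By Lemma \ref{Lbasic}(ii), $c^2$ commutes with $e$.  Let $A$ be the
subgroup generated by $z$ and the squares of all roots.  We have just
shown that $A$ is abelian, so all its elements are roots.  It is
clearly normal in $\Gamma$.

In $\Gamma/A$ we have $(ba)^2 = (ba^{-1})^2 = 1$.  Hence in this group
\[
ba^2b^{-1} = (bab)(b^{-1}ab^{-1}) = a^{-2}, \qquad
ab^2a^{-1} = (aba)(a^{-1}ba^{-1}) = b^{-2}.
\]
An odd element of $\Gamma$ is represented modulo $A$ by a word in $a$
and $b$ in which one of the two letters has odd exponent sum.  So
every odd element inverts either $a^2$ or $b^2$ modulo $A$.

On the other hand, $a^2 = t^{-1}s$ and $b^2 = s(a^{-1}ta)$ are
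products of roots, and each root is congruent to its inverse modulo
$A$.  By \eqref{Einvert}, we have $qa^2 = g'q$ and $qb^2 = g''q$,
where $g',g'' \in \Gamma$ are congruent to $a^2$ and $b^2$
respectively.  Therefore the image in $\Gamma/A$ of the support of $q$
is a finite nonempty set which is invariant under conjugation by $a^2$
and by $b^2$.  Let $g$ lie in the support of $q$.  Then for some $m
\ge 1$, the odd element $g$ commutes with both $a^{2m}$ and $b^{2m}$
modulo $A$.

Comparing the last two paragraphs, we find that $a^{4m} \in A$ or
$b^{4m} \in A$.  Thus $a$ or $b$ is a root.  But roots are even by
Lemma \ref{Lbasic}(i), and this contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CSeifert}]
Let $\alpha_1,\alpha_2 \ge 2$ be the multiplicities of the exceptional
fibers.  The base orbifold has Euler characteristic $1/\alpha_1 +
1/\alpha_2 - 1 \le 0$.  Hence $M$ is aspherical and the class $z$ of a
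regular fiber has infinite order \cite[\S 3]{Scott83}.  In particular
$\pi_1(M)$ is torsion-free.  By \cite[\S 5.3]{Orlik72}, the group
$\pi_1(M)$ has generators $a,c_1,c_2,z$ which satisfy
\[
aza^{-1} = z^{-1}, \quad c_iz = zc_i, \quad
c_i^{\alpha_i}z^{\beta_i} = 1, \quad c_1c_2a^2 = z^{\beta}
\]
for $i = 1,2$ and some integers $\beta_1,\beta_2,\beta$.  Put $b =
c_2a$.  Then $b$ inverts $z$, and both $ba^{-1} = c_2$ and $ba =
c_1^{-1}z^{\beta}$ have a positive power in $\langle z \rangle$.  Now
apply Theorem \ref{Tgeneral}.
\end{proof}

\end{document}
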